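\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{reminder}[theorem]{Reminder}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Zu}{Z^{\mathfrak u}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[A short proof of the Milnor--Wood inequality for klt varieties]
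{A short proof of the Milnor--Wood inequality and of uniformization for klt varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q30, 32M15, 14E30, 14H60, 53C24}

\begin{abstract}
We give a short proof of the theorem of Costantini and Greb that bounds the Toledo invariant on a klt variety of general type and describes the case of equality. The main point is to test slopes only on subsheaves preserved by the square of the Higgs field. The argument known for target groups of rank one then works in any rank, with no deformation to systems of Hodge bundles. As a result, the theorem holds for all classical simple Hermitian Lie groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Milnor--Wood inequality bounds the Toledo invariant of a representation into a Hermitian Lie group, and one expects the representations that attain the bound to be rigid. For complex hyperbolic lattices the general bound is due to Burger and Iozzi \cite{BI}, and the maximal representations of uniform lattices into classical groups were classified by Koziarz and Maubon \cite{KM17}. On an arbitrary variety of general type, maximality also becomes a criterion for uniformization by the ball. This was shown by Koziarz and Maubon \cite{KM10} for smooth varieties and by Costantini and Greb \cite{CG} for klt varieties. Both papers require the target to have rank at most two, because both rest on a case analysis of systems of Hodge bundles carried out in \cite{KM08}. Our aim is to show that this analysis is unnecessary, and that the case of equality can be settled directly.

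We first fix the terminology. A \emph{classical Hermitian Lie group} is a connected Lie group $G$ with finite centre that is locally isomorphic to one of
\begin{equation}\label{eq:list}
\begin{gathered}
\SU(p,q)\ \ (p\geq q\geq1),\qquad \SO_0(n,2)\ \ (n\geq3),\\
\Symp(2n,\bR)\ \ (n\geq3),\qquad \SO^*(2n)\ \ (n\geq5).
\end{gathered}
\end{equation}
The ranks are $q$, $2$, $n$ and $\lfloor n/2\rfloor$. The simple groups with smaller $n$ are locally isomorphic to groups in the first line. Let $\cY_G$ be the symmetric space of $G$, and $\omega_G$ its K\"ahler form, scaled so that the minimal holomorphic sectional curvature is $-1$.

Let $X$ be a complex projective klt variety of dimension $d\geq 2$ with $K_X$ big and nef, and let $\rho\colon\pi_1(X_\reg)\to G$ be a representation. For a smooth $\rho$-equivariant map $f$ from the universal cover of $X_\reg$ to $\cY_G$, the form $f^*\omega_G$ descends to $X_\reg$. The \emph{Toledo invariant} is
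\[
\tau(\rho)=\frac1{4\pi}\int_X f^*\omega_G\wedge c_1(K_X)^{d-1}:=\frac{1}{4\pi\,m^{d-1}}\int_C f^*\omega_G ,
\]
where $m$ is sufficiently divisible and $C\subset X_\reg$ is a smooth complete intersection of $d-1$ members of $|mK_X|$. Any two equivariant maps are equivariantly homotopic, so this agrees with the definition in \cite{CG}, where $f$ is taken to be harmonic. We call $\rho$ \emph{reductive} if the image of $\Ad\circ\rho$ has reductive Zariski closure.

\begin{theorem}\label{thm:main}
Let $X$ be a projective klt variety of dimension $d\geq2$ with $K_X$ big and nef, let $G$ be a classical Hermitian Lie group, and let $\rho\colon\pi_1(X_\reg)\to G$ be reductive. Then
\[
|\tau(\rho)|\leq\rk(G)\cdot\frac{K_X^d}{d+1}.
\]
Equality holds if and only if all of the following are true.
\begin{enumerate}
\item $G$ is locally isomorphic to $\SU(p,q)$ with $p\geq dq$.
\item The canonical model $X_\can$ is a quasi-\'etale quotient of a smooth ball quotient $Z$ by a finite group.
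\item The harmonic map $\Zu\to\cY_G$ of the induced representation $\rho_Z\colon\pi_1(Z)\to G$ is a holomorphic or antiholomorphic proper embedding of the universal cover $\Zu$. Its image is a totally geodesic complex hyperbolic $d$-space of holomorphic sectional curvature $-1/q$.
\end{enumerate}
\end{theorem}

For groups of rank at most two other than $\SO^*(10)$ this is \cite[Thm.~1.1]{CG}, where groups are likewise taken up to finite coverings. All of those groups lie in the first line of \eqref{eq:list}. We know of no earlier proof for the other groups.

Here is the idea. The Higgs bundle of a representation into $\SU(p,q)$ has the form $W\oplus V$, its Higgs field $\theta$ consists of maps $\beta\colon W\otimes T\to V$ and $\alpha\colon V\otimes T\to W$, where $T$ is the tangent sheaf, and $\tau(\rho)=\deg W$. If $W$ is semistable, for instance if $q=1$, the inequality follows from the semistability of $T$ and the fact that the Higgs subsheaf $W\oplus\beta(W\otimes T)$ has nonpositive degree. In general one would like to replace $W$ by its maximal destabilizing subsheaf $F$, but $F\oplus\beta(F\otimes T)$ need not be a Higgs subsheaf. The remedy is to \emph{maximize the slope only among the subsheaves of $W$ preserved by all products $\theta_\xi\theta_\eta$}, for $\xi,\eta\in T$. These do give Higgs subsheaves, and the slope estimate survives because $\beta$ commutes with the products.

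In the case of equality, $\beta$ becomes an isomorphism $W\otimes T\to V$ once a flat summand is discarded. This gives smoothness at once, and one computation of scalar curvature gives the rest.

We thus avoid the $\bC^*$-action and the case analysis of \cite{KM08}, as well as the rigidity argument that \cite{CG} quotes from \cite{KM10}. We also do not need Mochizuki's harmonic metrics on quasi-projective varieties, the nonabelian Hodge correspondence on klt spaces, or Takayama's theorem on fundamental groups, all of which enter in \cite{CG}. Apart from textbook results, we use maximally quasi-\'etale covers, harmonic maps on \emph{compact} K\"ahler manifolds, and the semistability of the tangent sheaf. The earlier proof uses these too.

Several ideas are borrowed. The passage to a cover of the canonical model comes from \cite{CG}. The estimate for semistable $W$ and the proof that maximality forces $\alpha=0$ come from \cite{KM08,KM10}. When $\alpha=0$, our proof of the inequality reduces to the argument with the maximal destabilizing subsheaf found in \cite{VZ} and \cite{KM08}; see \cite{Spi,CGT,Xu} for further results on holomorphic maps and variations of Hodge structure. On Riemann surfaces, the twisted Higgs bundle $(W,\alpha\beta)$ is familiar from the study of maximal representations \cite{BGG}. Lemma~\ref{lem:tensor} is a variant of the tensor product theorem for Hitchin pairs \cite{Sim92,BP}, and we prove it by the method used for vector bundles in \cite{And,BC}. Finally, playing the Gauss equation against a relation between Chern classes is in the spirit of \cite{EM}, and the pointwise estimate involved is close to that of \cite{Roy}.

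\subsection*{Outline of the paper}
Section~\ref{sec:back} states the results we quote, reduces the problem to representations of the fundamental group of a projective variety, and proves a lemma on slopes. Sections~\ref{sec:ineq} and~\ref{sec:eq} prove Theorem~\ref{thm:main} for $\SU(p,q)$ and $\SO_0(n,2)$, and with it the whole theorem of Costantini and Greb. Section~\ref{sec:rest} adds the other two families.

\section{Foundational material}\label{sec:back}

\subsection{Klt spaces and their covers}
We refer to \cite{KoMo} for klt singularities. A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties that is \'etale in codimension one.

\begin{reminder}\label{rem:can}
Let $X$ and $\rho$ be as in Theorem~\ref{thm:main}. The Basepoint-Free Theorem \cite[Thm.~3.3]{KoMo} gives a birational morphism $X\to X_\can$ onto a klt variety whose canonical divisor is ample and pulls back to $K_X$. It is an isomorphism over a smooth open set $U\subset X_\can$ whose complement has codimension at least two. We regard $U$ also as a subset of $X_\reg$.

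Let $\gamma\colon Z\to X_\can$ be a quasi-\'etale cover. Then $\gamma$ is \'etale over $U$, the divisor $K_Z=\gamma^*K_{X_\can}$ is ample, and $Z$ is klt \cite[Prop.~5.20]{KoMo}. The image of $\pi_1(Z_\reg)=\pi_1(\gamma^{-1}U)$ in $\pi_1(X_\reg)$ has finite index, so $\rho$ induces a reductive representation $\rho_Z$ of $\pi_1(Z_\reg)$. A general complete intersection curve lies in $U$, and its preimage is a complete intersection curve in $Z_\reg$. Hence
\begin{equation}\label{eq:mult}
\tau(\rho_Z)=\deg\gamma\cdot\tau(\rho),\qquad K_Z^d=\deg\gamma\cdot K_X^d .
\end{equation}
\end{reminder}

\begin{theorem}[{\cite[Thm.~1.5 and Sect.~8.1]{GKP}}]\label{thm:GKP}
Every projective klt variety has a quasi-\'etale cover $Y$ such that all finite-dimensional complex representations of $\pi_1(Y_\reg)$ factor through $\pi_1(Y)$.
\end{theorem}

\begin{prop}\label{prop:reduction}
Let $G_0$ be a group in \eqref{eq:list} locally isomorphic to $G$. There is a Galois quasi-\'etale cover $Z\to X_\can$ such that the action of $\pi_1(Z_\reg)$ on $\cY_G$ given by $\rho_Z$ comes from a reductive representation $\pi_1(Z)\to G_0$.
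\end{prop}

\begin{proof}
The preimage of the image of $\Ad\circ\rho$ under the finite covering $G_0\to\Ad(G)$ is a finitely generated linear group. By Selberg's lemma it has a torsion-free subgroup of finite index, and this subgroup injects into $\Ad(G)$. So $\Ad\circ\rho$ lifts to $G_0$ on a finite index subgroup of $\pi_1(U)$, which defines a quasi-\'etale cover $Z_1\to X_\can$. By Theorem~\ref{thm:GKP}, on a further cover $Z_2$ the lift factors through $\pi_1(Z_2)$. Let $Z$ be the Galois closure of $Z_2\to X_\can$; it is still \'etale over $U$. Reductivity is unaffected by finite coverings and by passing to subgroups of finite index.
\end{proof}

In view of \eqref{eq:mult}, we may work in the following situation. We return to $X$ only at the end of Section~\ref{sec:eq}.

\begin{setting}\label{setting}
$Z$ is a projective klt variety of dimension $d\geq2$ with $K_Z$ ample, $G$ is one of the matrix groups \eqref{eq:list}, and $\rho\colon\pi_1(Z)\to G$ is reductive. We put $\kappa=K_Z^d/d$.
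\end{setting}

\subsection{Higgs bundles}\label{sec:higgs}
The symmetric space $\cY_{p,q}$ of $\SU(p,q)$ consists of the negative definite $q$-planes in $\bC^{p,q}$. These are the graphs of the $p\times q$ matrices $x$ with $x^*x<1$, and the normalized K\"ahler form is
\begin{equation}\label{eq:potential}
\omega=2i\,\partial\bar\partial\Phi,\qquad
\Phi(x)=-\log\det(1-x^*x)=\tr(x^*x)+\tfrac12\tr\big((x^*x)^2\big)+\cdots.
\end{equation}
Thus $\omega/4\pi$ is the first Chern form of the tautological bundle of rank $q$. Complex conjugation of matrices is an automorphism of $\SU(p,q)$. It induces the antiholomorphic isometry $x\mapsto\bar x$, and so reverses the sign of the Toledo invariant.

Each group $G$ in \eqref{eq:list} is naturally a subgroup of some $\SU(p,q)$, with $\cY_G$ totally geodesic in $\cY_{p,q}$. Choose a projective resolution $\widetilde Z\to Z$ that is an isomorphism over $Z_\reg$. As $Z$ is normal, $\pi_1(\widetilde Z)\to\pi_1(Z)$ is onto. Corlette's theorem \cite{Cor} says that a reductive representation of the fundamental group of a compact manifold has an equivariant harmonic map. Applied to $\widetilde Z$, it gives a $\rho$-equivariant harmonic map
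\[
f\colon\widetilde Z\times_Z\Zu\longrightarrow\cY_G\subset\cY_{p,q}.
\]
We fix any such map. It splits the flat bundle $(E,D)$ on $\widetilde Z$ with fibre $\bC^{p,q}$ orthogonally as $E=W\oplus V$, where $W$ is negative definite of rank $q$, and
\begin{equation}\label{eq:c1}
c_1(W)=\tfrac1{4\pi}[f^*\omega].
\end{equation}
Write $D=\nabla+\theta+\theta^*$, where the connection $\nabla$ preserves the two summands and the $(1,0)$-form $\theta$ exchanges them. The components of $\theta$ are denoted by
\[
\beta\colon W\otimes T_{\widetilde Z}\to V,\qquad\alpha\colon V\otimes T_{\widetilde Z}\to W .
\]
As forms with values in $\Hom(W,V)=f^*T^{1,0}\cY_{p,q}$, we have $\beta=\partial f$ and $\alpha^*=\bar\partial f$.

\begin{theorem}[{\cite{Sam}, \cite[Sect.~1]{Sim92}}]
The map $f$ is pluriharmonic. The operator $\nabla^{0,1}$ defines holomorphic structures on $W$ and $V$ for which $\theta$ is holomorphic, and
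\begin{equation}\label{eq:commute}
\theta_\xi\theta_\eta=\theta_\eta\theta_\xi\qquad\text{for all }\xi,\eta\in T_{\widetilde Z}.
\end{equation}
\end{theorem}

\subsection{Semistability results}
We quote two results and prove a third. For a smooth projective curve $C\subset Z_\reg$, a \emph{Higgs subsheaf} of $E|_C$ will mean a coherent subsheaf preserved by $\theta_\xi$ for all $\xi\in T_Z|_C$, whether or not $\xi$ is tangent to $C$. Since $f$ is pluriharmonic, it is harmonic along $C$, and the Chern--Weil formula gives the following.

\begin{theorem}[{\cite[Lem.~3.2 and Prop.~3.3]{Sim88}}]\label{thm:CW}
A Higgs subsheaf of $E|_C$ has degree at most zero. If its degree is zero, it is a subbundle and is $D$-parallel along $C$.
\end{theorem}

The second result is Guenancia's theorem that $T_Z$ is semistable with respect to $K_Z$, combined with Flenner's restriction theorem.

\begin{theorem}[{\cite[Thm.~A]{Gue}, \cite{Fle}}]\label{thm:tangent}
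For $m$ large and divisible, the intersection of $d-1$ general members of the very ample system $|mK_Z|$ is a smooth curve $C\subset Z_\reg$ on which $T_Z|_C$ is semistable.
\end{theorem}

For the third, let $C$ be any smooth projective curve and $S$ a vector bundle on it. We write $\mu=\deg/\rk$ for the slope.

\begin{definition}
An \emph{$S$-module} is a coherent sheaf $F$ on $C$ together with an $\cO_C$-linear map $F\otimes S\to F$. Submodules, quotients and morphisms are required to respect this map. A nonzero locally free module is \emph{semistable} if no nonzero submodule has larger slope. If $T$ is a vector bundle, then $F\otimes T$ is a module, with $S$ acting on the first factor.
\end{definition}

\begin{reminder}\label{rem:HN}
Kernels, images, sums and saturations of modules are modules. The basic facts on semistability therefore hold with their usual proofs. A nonzero morphism $F\to Q$ of semistable modules forces $\mu(F)\leq\mu(Q)$. Every nonzero locally free module has a \emph{maximal destabilizing submodule}, the largest submodule of maximal slope, which is saturated and semistable. Finally, semistability is preserved by pull-back under a finite morphism $\nu\colon C'\to C$ of smooth curves. Indeed, one may assume that $\nu$ is Galois. The maximal destabilizing submodule of $\nu^*F$ is then a Galois-invariant subbundle, so it is the pull-back of a submodule of $F$.
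\end{reminder}

\begin{lemma}\label{lem:tensor}
Let $F$ be a semistable module and $T$ a semistable vector bundle. Then every quotient module $R$ of $F\otimes T$ satisfies
\[
\deg R\geq\rk R\cdot\big(\mu(F)+\mu(T)\big).
\]
\end{lemma}

\begin{proof}
Among the nonzero locally free quotient modules of $F\otimes T$, choose $Q$ of minimal slope. It is semistable. Since torsion has nonnegative degree, it suffices to show that $\delta:=\mu(Q)-\mu(F)$ is at least $\mu(T)$. Let $N\neq0$ be the image of $T\to\mathcal{H}om(F,Q)$. Then $\mu(T)\leq\mu(N)$, and the local sections of $N$ are morphisms of modules.

Let $\nu\colon C'\to C$ be a finite morphism of smooth curves and $L\subset\nu^*N$ a line subbundle. Then $\nu^*F\otimes L\to\nu^*Q$ is a nonzero morphism of semistable modules, so $\deg L\leq\delta\deg\nu$. On the projective bundle of lines in $N$, this says that the class $h=c_1(\cO(1))+\delta\cdot[\text{fibre}]$ is nonnegative on every curve that dominates $C$. It is positive on curves in fibres, so it is nef. By Kleiman's theorem \cite[Thm.~1.4.9]{Laz}, a nef class has nonnegative top self-intersection. Thus
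\[
0\leq h^{\rk N}=-\deg N+\delta\rk N,
\]
and $\mu(T)\leq\mu(N)\leq\delta$.
\end{proof}

\section{The main result}\label{sec:main}

We work in Setting~\ref{setting}. Fix a curve $C$ as in Theorem~\ref{thm:tangent}, put $T=T_Z|_C$, and divide all degrees on $C$ by $m^{d-1}$. Then $T$ is semistable of rank $d$ and slope $-\kappa$.

\subsection{The inequality}\label{sec:ineq}

\begin{theorem}\label{thm:ineq}
If $G=\SU(p,q)$, then $|\tau(\rho)|\leq qK_Z^d/(d+1)$. If $G=\SO_0(n,2)$, then $|\tau(\rho)|\leq K_Z^d/d<2K_Z^d/(d+1)$.
\end{theorem}

In this subsection all bundles are restricted to $C$. Take $S=T\otimes T$, and make $W$ and $V$ into $S$-modules by letting $\xi\otimes\eta$ act as $\theta_\xi\theta_\eta$. We make two observations.
\begin{enumerate}
\item[(a)] The map $\beta\colon W\otimes T\to V$ is a morphism of modules, because $\theta_\zeta$ commutes with $\theta_\xi\theta_\eta$ by \eqref{eq:commute}.
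\item[(b)] If $F\subset W$ is a submodule, then $F\oplus\beta(F\otimes T)$ is a Higgs subsheaf, because $\theta_\xi(\theta_\eta F)\subset F$.
\end{enumerate}

\begin{prop}\label{prop:key}
Every nonzero submodule of $W$ has slope at most $K_Z^d/(d+1)$. If $W$ itself has this slope, then $\beta\colon W\otimes T\to V$ is injective on every fibre over $C$.
\end{prop}

\begin{proof}
Let $F$ be the maximal destabilizing submodule of $W$, and let $R=\beta(F\otimes T)$. Their ranks $w$ and $r$ satisfy $r\leq dw$. By (b) and Theorem~\ref{thm:CW}, and then by (a) and Lemma~\ref{lem:tensor},
\[
0\geq\deg F+\deg R\geq w\,\mu(F)+r\big(\mu(F)-\kappa\big).
\]
Therefore
\[
\mu(F)\leq\frac{r}{w+r}\,\kappa\leq\frac{d}{d+1}\,\kappa=\frac{K_Z^d}{d+1}.
\]
If $\mu(W)$ attains this bound, then $F=W$ and all the inequalities are equalities. So $r=dq$, which means that $W\otimes T\to R$ is an isomorphism. Also $\deg(W\oplus R)=0$, so $R$ is a subbundle of $V$ by Theorem~\ref{thm:CW}.
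\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
For $G=\SU(p,q)$ we have $\tau(\rho)=\deg W=q\,\mu(W)$ by \eqref{eq:c1}. Apply Proposition~\ref{prop:key} to $\rho$ and to its complex conjugate.

For $G=\SO_0(n,2)\subset\SU(n,2)$, the bundle $W$ is the complexification of an oriented real plane bundle. Its two isotropic lines give a splitting $W=L\oplus L^{-1}$, which is $\nabla$-parallel and hence holomorphic. The space $\cY_G$ is an open subset of the quadric of isotropic lines, and $\omega_G/4\pi$ is the Chern form of the tautological line bundle, see \cite[Sect.~2]{KM10}. After exchanging $L$ and $L^{-1}$ if necessary, we therefore have $|\tau(\rho)|=\deg L$.

If $L$ is a submodule of $W$, then $\deg L<\kappa$ by Proposition~\ref{prop:key}. If not, the map $L\otimes T\otimes T\to W/L=L^{-1}$ is nonzero. It gives a nonzero map $L\otimes T\to L^{-1}\otimes T^\vee$ of semistable vector bundles. Hence $\deg L-\kappa\leq-\deg L+\kappa$, that is, $\deg L\leq\kappa$.
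\end{proof}

\subsection{The equality case}\label{sec:eq}

\begin{theorem}\label{thm:eq}
Suppose that $G=\SU(p,q)$ and $\tau(\rho)=qK_Z^d/(d+1)$. Then $p\geq dq$, the variety $Z$ is smooth, and $f$ maps $\Zu$ biholomorphically onto a closed, totally geodesic complex hyperbolic $d$-space in $\cY_{p,q}$ of holomorphic sectional curvature $-1/q$.
\end{theorem}

We first draw the consequences of the injectivity of $\beta$.

\begin{prop}\label{prop:smooth}
Under these assumptions $p\geq dq$, the variety $Z$ is smooth, and $f$ is a holomorphic immersion of $\Zu$ into a translate of $\cY_{dq,q}\subset\cY_{p,q}$. Moreover,
\begin{equation}\label{eq:classes}
q\,c_1(K_Z)=(d+1)\,c_1(W)\quad\text{in }H^2(Z,\bR).
\end{equation}
\end{prop}

\begin{proof}
Let $Z^\circ\subset Z_\reg$ be the Zariski open set over which $\beta\colon W\otimes T_Z\to V$ is injective on fibres. It contains $C$ by Proposition~\ref{prop:key}, so $p\geq dq$. Being a complete intersection of ample divisors, $C$ meets every divisor of $Z$. Hence $Z\setminus Z^\circ$ has codimension at least two.

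\emph{Step 1: $f$ is holomorphic.} At a point of $Z^\circ$, take $v\in V$ and linearly independent tangent vectors $\xi,\eta$; here we use $d\geq2$. By \eqref{eq:commute},
\[
\beta(\alpha_\eta v\otimes\xi-\alpha_\xi v\otimes\eta)=0,
\]
so $\alpha_\xi v=0$. Thus $\alpha$ vanishes on $Z^\circ$, hence on $\widetilde Z$, and $f$ is holomorphic. Its matrix entries descend along the proper modification $\widetilde Z\times_Z\Zu\to\Zu$, since $\Zu$ is normal. We now regard $f$ as a holomorphic map on $\Zu$.

\emph{Step 2: reduction to $p=dq$.} Consider the subbundle $E'=W\oplus\beta(W\otimes T_Z)$ of $E|_{Z^\circ}$. On every smooth complete intersection of $d-1$ members of $|mK_Z|$ that lies in $Z^\circ$, it is a Higgs subsheaf of degree $(d+1)\deg W-qK_Z^d=0$. By Theorem~\ref{thm:CW}, it is $D$-parallel along all these curves. Their tangent lines are dense in $\bP(T_{Z^\circ})$. Indeed, the choices of a tangent line and of $d-1$ hyperplanes containing it form an irreducible variety, in which our curves define a nonempty open set. By continuity, $E'$ is $D$-parallel on $Z^\circ$.

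The preimage of $Z^\circ$ in $\Zu$ is connected and dense. So $E'$ comes from a $\rho$-invariant subspace of $\bC^{p,q}$ of signature $(dq,q)$, which contains the plane $f(z)$ for every $z\in\Zu$. We replace $\bC^{p,q}$ by this subspace. Then $\rho$ takes values in $\mathrm U(dq,q)$, the map $f$ takes values in $\cY_{dq,q}$, and $\beta$ is an isomorphism over $Z^\circ$.

\emph{Step 3: $Z$ is smooth.} Pulling back the tautological subbundle and quotient bundle by $f$, we extend $W$ and $V$ from $Z_\reg$ to holomorphic vector bundles on $Z$. Let $T_Z$ be the sheaf of derivations of $\cO_Z$, which is reflexive. Locally $W\subset\cO_Z^{\,p+q}$ and $V=\cO_Z^{\,p+q}/W$, and the formula
\[
\beta(s\otimes\xi)=\xi(s)\bmod W
\]
extends $\beta$ to $Z$. A map of reflexive sheaves on a normal space that is an isomorphism in codimension one is an isomorphism. Hence $\beta\colon W\otimes T_Z\cong V$ on all of $Z$.

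Near a point $z\in Z$, the sheaf $T_Z$ is now a direct summand of a free sheaf. So it is free, with a basis $\xi_1,\dots,\xi_d$. If $s$ is a local section of $W$ with $s(z)\neq0$, then the vectors $\xi_i(s)(z)$ are linearly independent. Hence the $\xi_i(z)$ are linearly independent in the Zariski tangent space at $z$. Composing the local flows of the $\xi_i$ gives a holomorphic germ $(\bC^d,0)\to(Z,z)$ with injective differential, that is, a closed embedding. As $(Z,z)$ is reduced and irreducible of dimension $d$, this is an isomorphism.

So $Z$ is smooth, and $f$ is an immersion because $\beta=\partial f$ is an isomorphism. Finally, $E$ is flat, so $-c_1(W)=c_1(V)=d\,c_1(W)-q\,c_1(K_Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
The submanifold $\cY_{dq,q}\subset\cY_{p,q}$ is closed and totally geodesic, and the inclusion is isometric by \eqref{eq:potential}. So we may assume that $p=dq$. The form $f^*\omega$ is a K\"ahler form on $Z$. In local coordinates, put
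\[
g_{i\bar j}=\partial_i\bar\partial_j(\Phi\circ f),\qquad
\sigma=\sum_{i,j}g^{i\bar j}\,\partial_i\bar\partial_j\log\det g .
\]
The function $\sigma$ is a negative multiple of the scalar curvature. It is the trace of the Chern form of $K_Z$ with respect to $f^*\omega/4\pi$. By \eqref{eq:c1} and \eqref{eq:classes}, its mean value over $Z$ is $d(d+1)/q$.

We now compute $\sigma$ at an arbitrary point, whose image we move to $0\in\cY_{dq,q}$. Let $b_1,\dots,b_d$ be a basis of the image of $df$, orthonormal for the norm $|x|^2=\tr(x^*x)$. Use the functions $z_i=\tr(b_i^*f)$ as coordinates. Then $f=b+Q+O(|z|^3)$, where $b=\sum z_ib_i$, the term $Q$ is quadratic in $z$, and $f-b$ is orthogonal to all $b_i$. Here $Q$ represents the second fundamental form of $f$ at the point. By \eqref{eq:potential},
\[
\Phi\circ f=|z|^2+\Psi+O(|z|^5),\qquad\Psi=|Q|^2+\tfrac12\tr\big((b^*b)^2\big).
\]
With $\Delta=\sum\partial_i\bar\partial_i$, we get $\log\det g=\Delta\Psi+O(|z|^3)$, and therefore
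\[
\sigma(0)=\Delta^2\Psi=\sum_{i,j}|\partial_i\partial_jQ|^2+\Big|\sum_ib_i^*b_i\Big|^2+\Big|\sum_ib_ib_i^*\Big|^2 .
\]
The last two matrices have trace $d$, and their sizes are $q$ and $dq$. The Cauchy--Schwarz inequality gives
\[
\sigma(0)\geq\frac{d^2}{q}+\frac{d^2}{dq}=\frac{d(d+1)}q .
\]
This is the mean value of $\sigma$, so equality holds at every point. Thus $Q=0$ and $\sum b_ib_i^*=\frac1qI_{dq}$ everywhere.

The first condition says that $f$ is totally geodesic. The second says that the square matrix $\sqrt q\,(b_1|\cdots|b_d)$ is unitary. After acting by $\mathrm U(dq)$, we may assume that this matrix is the identity at one chosen point. There, $f$ is tangent to
\[
\cB=\{z\otimes I_q: z\in\bC^d,\ |z|<1\}\subset\cY_{dq,q}.
\]
The set $\cB$ is closed and totally geodesic, since it is the fixed locus of the isometries $x\mapsto(I_d\otimes u)\,x\,u^{-1}$, $u\in\mathrm U(q)$. On $\cB$ we have $\Phi=-q\log(1-|z|^2)$, so $\cB$ is complex hyperbolic $d$-space of holomorphic sectional curvature $-1/q$. Being totally geodesic, $f$ maps $\Zu$ into $\cB$. It is a local isometry from a complete manifold, hence a covering of $\cB$, hence biholomorphic onto $\cB$.
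\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $G$ locally isomorphic to $\SU(p,q)$ or $\SO_0(n,2)$]
Choose a Galois cover $Z\to X_\can$ as in Proposition~\ref{prop:reduction}. The inequality follows from \eqref{eq:mult} and Theorem~\ref{thm:ineq}, and it is strict for $\SO_0(n,2)$. If equality holds, apply Theorem~\ref{thm:eq} to the representation $\pi_1(Z)\to\SU(p,q)$ or to its complex conjugate, according to the sign of $\tau(\rho)$. In particular $Z$ is smooth, so the $G$-valued representation $\rho_Z$ of Reminder~\ref{rem:can} is defined on $\pi_1(Z)$. Since $f$ was an arbitrary equivariant harmonic map, we obtain (1)--(3).

Conversely, assume (1)--(3), and let $f$ be the map in (3). For the appropriate sign, $\pm f^*\omega_G$ is a K\"ahler form on $Z$ of constant holomorphic sectional curvature $-1/q$. Hence $c_1(K_Z)=\pm\frac{d+1}{4\pi q}[f^*\omega_G]$, so that $|\tau(\rho_Z)|=qK_Z^d/(d+1)$. By \eqref{eq:mult}, equality holds for $\rho$.
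\end{proof}

\subsection{The remaining classical groups}\label{sec:rest}
The groups in the second line of \eqref{eq:list} are not covered by \cite{CG}. To finish the proof of Theorem~\ref{thm:main}, we show that the inequality is strict for them. We return to the notation of Section~\ref{sec:ineq}.

\begin{prop}\label{prop:second}
We have $|\deg W|\leq(p+q)\kappa/4$.
\end{prop}

\begin{proof}
Taking maximal destabilizing submodules repeatedly, we filter $W$ by submodules $W_i$ such that the $W_i/W_{i-1}$ are semistable modules of ranks $w_i$ and decreasing slopes $\mu_i$. Put $R_i=\beta(W_i\otimes T)$ and
\[
r_i=\rk(R_i/R_{i-1}),\qquad e_i=w_i\mu_i+r_i(\mu_i-\kappa).
\]
By (a), $R_i/R_{i-1}$ is a quotient module of $(W_i/W_{i-1})\otimes T$. Lemma~\ref{lem:tensor}, (b) and Theorem~\ref{thm:CW} give $e_1+\dots+e_j\leq\deg(W_j\oplus R_j)\leq0$ for all $j$. From now on we sum only over the indices with $\mu_i>0$. Summation by parts gives $\sum\mu_ie_i\leq0$, so
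\[
\kappa\deg W\leq\sum(\kappa w_i\mu_i-\mu_ie_i)=\sum(w_i+r_i)\,\mu_i(\kappa-\mu_i)\leq(p+q)\frac{\kappa^2}4 .
\]
The same argument applies with $W$ and $V$ exchanged, and $\deg V=-\deg W$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
The groups $\Symp(2n,\bR)$ and $\SO^*(2n)$ lie in $\SU(n,n)$. Their symmetric spaces consist of the symmetric and of the skew-symmetric matrices in $\cY_{n,n}$, respectively. By \eqref{eq:potential}, the holomorphic sectional curvature at $0$ in the direction $b$ is $-|b^*b|^2/|b|^4$. Its minimum is $-1$ on symmetric matrices. It is $-1/2$ on skew-symmetric matrices, whose nonzero singular values come in pairs. So $\omega$ restricts to $\omega_G$ in the first case and to $2\omega_G$ in the second.

For $\Symp(2n,\bR)$, Proposition~\ref{prop:second} now gives
\[
|\tau(\rho)|=|\deg W|\leq\frac{n}{2d}K_Z^d<n\,\frac{K_Z^d}{d+1}.
\]
For $\SO^*(2n)$ with $n\geq5$ we have $2d<n(d-1)$, and so
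\[
|\tau(\rho)|=\tfrac12|\deg W|\leq\frac{n}{4d}K_Z^d<\frac{n-1}2\cdot\frac{K_Z^d}{d+1}\leq\rk(G)\,\frac{K_Z^d}{d+1}.
\]
Proposition~\ref{prop:reduction} and \eqref{eq:mult} carry these strict inequalities over to $X$.
\end{proof}

\begin{thebibliography}{KoMo98}

\bibitem[And11]{And} Y.~Andr\'e, \emph{On nef and semistable hermitian lattices, and their behaviour under tensor product}, Tohoku Math. J. \textbf{63} (2011).

\bibitem[BC13]{BC} J.-B.~Bost and H.~Chen, \emph{Concerning the semistability of tensor products in Arakelov geometry}, J. Math. Pures Appl. \textbf{99} (2013).

\bibitem[BGG03]{BGG} S.~Bradlow, O.~Garc\'ia-Prada and P.~Gothen, \emph{Surface group representations and $\mathrm U(p,q)$-Higgs bundles}, J. Differential Geom. \textbf{64} (2003).

\bibitem[BI07]{BI} M.~Burger and A.~Iozzi, \emph{Bounded differential forms, generalized Milnor--Wood inequality and an application to deformation rigidity}, Geom. Dedicata \textbf{125} (2007).

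\bibitem[BP11]{BP} V.~Balaji and A.~J.~Parameswaran, \emph{Tensor product theorem for Hitchin pairs -- an algebraic approach}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem[CG23]{CG} M.~Costantini and D.~Greb, \emph{Milnor--Wood inequality for klt varieties of general type and uniformization}, arXiv preprint, August 2023.

\bibitem[CGT26]{CGT} M.~Costantini, D.~Greb and C.~Tamborini, \emph{Arakelov inequalities and characterization of totally geodesic ball quotients in $\mathcal A_g$}, arXiv:2609.37023.

\bibitem[Cor88]{Cor} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988).

\bibitem[EM95]{EM} P.~Eyssidieux and N.~Mok, \emph{Characterization of certain holomorphic geodesic cycles on Hermitian locally symmetric manifolds of the noncompact type}, in: Modern Methods in Complex Analysis, Ann. of Math. Stud. \textbf{137}, 1995.

\bibitem[Fle84]{Fle} H.~Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. \textbf{59} (1984).

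\bibitem[GKP16]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. \textbf{165} (2016).

\bibitem[Gue16]{Gue} H.~Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. \textbf{3} (2016).

\bibitem[KM08]{KM08} V.~Koziarz and J.~Maubon, \emph{Representations of complex hyperbolic lattices into rank 2 classical Lie groups of Hermitian type}, Geom. Dedicata \textbf{137} (2008).

\bibitem[KM10]{KM10} V.~Koziarz and J.~Maubon, \emph{The Toledo invariant on smooth varieties of general type}, J. Reine Angew. Math. \textbf{649} (2010).

\bibitem[KM17]{KM17} V.~Koziarz and J.~Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. \textbf{185} (2017).

\bibitem[KoMo98]{KoMo} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

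\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[Roy80]{Roy} H.~L.~Royden, \emph{The Ahlfors--Schwarz lemma in several complex variables}, Comment. Math. Helv. \textbf{55} (1980).

\bibitem[Sam86]{Sam} J.~H.~Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. \textbf{49} (1986).

\bibitem[Sim88]{Sim88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[Spi14]{Spi} M.~Spinaci, \emph{Rigidity of maximal holomorphic representations of K\"ahler groups}, arXiv:1409.2816.

\bibitem[VZ07]{VZ} E.~Viehweg and K.~Zuo, \emph{Arakelov inequalities and the uniformization of certain rigid Shimura varieties}, J. Differential Geom. \textbf{77} (2007).

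\bibitem[Xu26]{Xu} W.-Y.~Xu, \emph{Sharp Arakelov inequalities and ball uniformization}, arXiv:2612.26052.

\end{thebibliography}

\end{document}
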